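\documentclass[a4paper,10pt]{article}
\title{On the separation of measure from category\\ and the perfect set property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\all}[1]{\textbf{\textup{all}}(\textup{\textsc{#1}})}
\newcommand{\bp}{\all{Baire}}
\newcommand{\lm}{\all{Lebesgue}}
\newcommand{\psp}{\all{Perfect}}
\newcommand{\spl}{\all{Split}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\Sa}{\mathbf{S}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Am}{\mathsf{Am}}
\newcommand{\bv}[1]{\Vert #1\Vert}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\conc}{{}^\smallfrown}
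\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\E}{\mathrel{E}}
\newcommand{\0}{\mathbf{0}}

\begin{document}
\maketitle

\begin{abstract}
From an inaccessible cardinal we build a model of ZF+DC where all sets of reals have the Baire property and the perfect set property, while some set is not Lebesgue measurable. This answers a question of Laguzzi in a strong form. In the opposite direction, we prove in ZF+DC that the Baire property does imply measurability once the perfect set property is strengthened to Spinas's dichotomy for splitting families. It follows that Solecki's covering property implies that all sets are measurable, and so does comeager uniformization together with Ramsey uniformization.
\end{abstract}

\section{Introduction}

In Solovay's model \cite{So70} every set of reals is Lebesgue measurable, has the Baire property, and is countable or has a perfect subset. We denote these three statements by $\lm$, $\bp$ and $\psp$. At the second projective level the three properties are linearly ordered: for $\mathbf{\Sigma}^1_2$ sets the perfect set property implies measurability, which by Bartoszy\'nski and Raisonnier--Stern implies the Baire property (see \cite{BJ95}, chapter 9). For the family of all sets, the classical separations are the following.

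\begin{theorem} \label{thm:known}
Relative to an inaccessible, each of the following is consistent with \textup{ZF+DC}:
\begin{enumerate}
\item[(i)] $\bp\wedge\neg\lm\wedge\neg\psp$ \textup{(Shelah \cite{Sh84}; no inaccessible is needed)};
\item[(ii)] $\lm\wedge\neg\bp$ \textup{(Shelah \cite{Sh85})};
\item[(iii)] $\psp\wedge\neg\bp\wedge\neg\lm$ \textup{(Di Prisco--Todor\v{c}evi\'c \cite{DT98})}.
\end{enumerate}
\end{theorem}

Friedman and Schrittesser \cite{FS20} obtained a projective version of (ii), and Laguzzi \cite{La14} adapted its proof to separate Silver measurability from Miller and Lebesgue measurability, with $\omega_1$ inaccessible by reals. The model for (i) is of a different kind. It satisfies $\omega_1^L=\omega_1$, and by Raisonnier \cite{Ra84} any set of $\aleph_1$ reals already yields a non-measurable set. Laguzzi asked (\cite{La14}, Q6) whether $\bp\wedge\neg\lm$ is possible when $\omega_1$ is inaccessible by reals. Our first result gives a positive answer, even under $\psp$, which makes $\omega_1$ inaccessible by reals and excludes sets of $\aleph_1$ reals altogether.

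\begin{theorem} \label{thm:model}
The theory
\[
\textup{ZF}+\textup{DC}+\bp+\psp+\neg\lm
\]
is equiconsistent with \textup{ZFC} plus an inaccessible cardinal. In our model, $2^\omega$ is the union of an $\omega_1$-sequence of null sets.
\end{theorem}

Our second result shows that this separation cannot be pushed much further. A family $\mathcal Z\subseteq\mathcal P(\omega)$ is \emph{countably splitting} if any countably many infinite subsets of $\omega$ are split by a single member of $\mathcal Z$. Spinas \cite{Sp04} proved that every analytic countably splitting family contains a closed one.

\begin{definition} \label{def:principles}
We consider the following statements about arbitrary sets.
\begin{itemize}
\item $\spl$: every countably splitting family has an analytic countably splitting subfamily.
\item The \emph{covering property}: for every family $\mathcal F$ of closed subsets of a Polish space, a set not covered by countably many members of $\mathcal F$ has an analytic subset that is not so covered.
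\item \emph{Comeager (measure) uniformization}: every $R\subseteq 2^\omega\times 2^\omega$ with full domain is uniformized by a Borel function on a comeager (co-null) Borel set.
\item \emph{Ramsey uniformization}: every $R\subseteq[\omega]^\omega\times 2^\omega$ with full domain is uniformized by a Borel function on $[u]^\omega$, for some infinite $u$.
\item \emph{$\ell$-regularity}: every strongly dominating set contains the body of a Laver tree. Here $A\subseteq\omega^\omega$ is \emph{strongly dominating} if for every $d:\omega^{<\omega}\to\omega$ some $h\in A$ satisfies $h(n)\geq d(h\res n)$ for almost all $n$.
\end{itemize}
\end{definition}

All of them hold in Solovay's model. For the covering property, usually stated with $G_\delta$ subsets, see \cite{Sol94} and \cite{DT98}; for uniformization see \cite{So70}, \cite{ST19} and \cite{MS21}; for $\ell$-regularity see \cite{GRSS95} and \cite{BL99}. We will see that $\spl$ is a strengthening of $\psp$.

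\begin{theorem}[ZF+DC] \label{thm:positive}\
\begin{enumerate}
\item[(i)] $\bp\wedge\spl\Rightarrow\lm$.
\item[(ii)] The covering property implies $\lm$, and so does the $\aleph_0$-dimensional open dihypergraph dichotomy for all sets of reals.
\item[(iii)] Comeager uniformization, together with either $\ell$-regularity or Ramsey uniformization, implies $\lm$, measure uniformization and $\psp$.
\end{enumerate}
\end{theorem}

The dichotomy in (ii) is due to Carroy, Miller and Soukup \cite{CMS20}. Its relation to measurability is raised by Schlicht and Szir\'aki \cite{SS23}, who point out that the proof for category has no analogue, as the null ideal is not generated by closed sets. Part (iii) is in contrast with the behaviour of the associated forcings, since neither Cohen nor Mathias forcing adds a random real.

The article is organized as follows. Section \ref{sec:prelim} fixes notation. Section \ref{sec:tools} develops the tools for theorem \ref{thm:model}: steady group actions, an amalgamation modulo finite changes, and two amoeba-like forcings. The model is built in section \ref{sec:model}. Section \ref{sec:positive}, which does not depend on sections \ref{sec:tools} and \ref{sec:model}, proves theorem \ref{thm:positive}. We end with some questions.

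\section{Preliminaries} \label{sec:prelim}

We identify $2^\omega$ with $\mathcal P(\omega)$. We write $\mu$ for the usual measure, $[\sigma]$ for the basic open set given by a string $\sigma$, and $\sigma\unlhd\tau$ when $\tau$ extends $\sigma$. For descriptive set theory we refer to \cite{Ke95}.

In sections \ref{sec:tools} and \ref{sec:model} the ground model $V$ satisfies ZFC and $\kappa$ is inaccessible. ``Generic'' means generic over $V$; as usual, statements about all generic filters abbreviate forcing statements. If $\A$ is a complete subalgebra of $\B$, the \emph{projection} of $b\in\B$ is the least element of $\A$ above $b$. Projections preserve suprema, and an $\A$-generic filter containing the projection of $b$ extends to a $\B$-generic filter containing $b$. Complete homomorphisms need not be injective; they are applied to names for reals bit by bit. Direct limits are always completed, and $\B\otimes P$ is the completion of the forcing product.

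Split $\omega$ into consecutive intervals $K_m$ with $|K_m|=2^m$. For $u\subseteq\omega$ put
\[
d_m(u)=2^{-m}|u\cap K_m|,\qquad \nu(u)=\sup_m d_m(u).
\]
Let $x\E y$ iff $\lim_m d_m(x\sd y)=0$, and for $c\in2^\omega$ let
\[
N_c=\{y\in2^\omega:\liminf_m d_m(y\sd c)=0\}.
\]
The set $N_c$ depends only on the $E$-class of $c$. It is null by the Borel--Cantelli lemma, since Chebyshev's inequality gives $\mu\{y:d_m(y\sd c)\leq1/4\}\leq4\cdot2^{-m}$. Measurability will fail through the following well-known fact.

\begin{fact}[ZF+DC] \label{fact:fubini}
If $2^\omega$ is the union of a well-ordered sequence $\langle N_\alpha:\alpha<\lambda\rangle$ of null sets, then $\lm$ fails.
\end{fact}
\begin{proof}
Let $\gamma$ be least such that $Y=\bigcup_{\alpha<\gamma}N_\alpha$ is not null; it is a limit ordinal. Let $\rho(y)$ be the least $\alpha$ with $y\in N_\alpha$. All vertical sections of $\{(y,z)\in Y^2:\rho(z)\leq\rho(y)\}$ are null. Under $\lm$ this set and its mirror image are null by Fubini's theorem. But they cover $Y^2$.
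\end{proof}

\section{Steady actions and amalgamation} \label{sec:tools}

We will add Cohen reals $c_\xi$, $\xi<\kappa$, and retain in the final model only the sequence of their $E$-classes. The construction has to keep $2^\omega$ covered by the sets $N_{c_\xi}$, and to prevent these classes from defining $\aleph_1$ distinct reals. One continuity property, which we call steadiness, takes care of both. It is modelled on the convergence clause in Shelah's sweetness \cite{Sh84} and in its topological version by Stern \cite{St85}. Unlike sweetness, it allows us to collapse cardinals.

\paragraph{Steady actions.}
Let $\C_\kappa$ be the Cohen algebra adding $c=\langle c_\xi:\xi<\kappa\rangle\in(2^\omega)^\kappa$. For finite $I\subseteq\kappa$, the group $\Gamma_I=\mathrm{Sym}(2^I)^\omega$, computed in $V$, acts on such sequences: the $k$th component of $g$ is applied to $\langle c_\xi(k):\xi\in I\rangle$, and the coordinates outside $I$ are left alone. Thus $\Gamma_I\subseteq\Gamma_J$ for $I\subseteq J$, and groups with disjoint index sets commute. For $A\subseteq\kappa$ put
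\[
\Gamma_A=\bigcup\{\Gamma_I:I\subseteq A\text{ finite}\},\qquad\Gamma^\alpha=\Gamma_{[\alpha,\kappa)}.
\]
These groups contain the permutations of finitely many coordinates. A \emph{flip on $A$} is a finite set $f\subseteq A\times\omega$, viewed as the element of $\Gamma_A$ that changes exactly these bits. We write $f_\xi$ for its sections, $f\res I=f\cap(I\times\omega)$ and $\nu(f)=\max_\xi\nu(f_\xi)$.

The groups act on $\C_\kappa$ in such a way that, if $H$ is generic with sequence $c$, then $gH=\{gb:b\in H\}$ is generic with sequence $gc$.

\begin{definition} \label{def:algebra}
Let $\alpha<\kappa$. Let $\B$ be a complete Boolean algebra having $\C_\kappa$ as a complete subalgebra, with an action of $\Gamma^\alpha$ by automorphisms that extends the action on $\C_\kappa$. For $\alpha\subseteq A\subseteq\kappa$, let $\B(A)$ be the complete subalgebra of elements fixed by $\Gamma_{\kappa\setminus A}$. An element $b\in\B$ is
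\begin{itemize}
\item \emph{$\alpha$-finite} if $b\in\B(\alpha\cup J)$ for some finite $J$;
\item \emph{steady} if the following holds for every finite $I\subseteq[\alpha,\kappa)$ and every sequence $\langle g_n:n\in\omega\rangle\in V$ in $\Gamma_I$: whenever $H\ni b$ is generic and $g_nc\to c$ pointwise, $b\in g_nH$ for almost all $n$.
\end{itemize}
We call $\B$ an \emph{$\alpha$-algebra} if
\begin{enumerate}
\item[(A1)] the $\alpha$-finite elements are dense;
\item[(A2)] $|\B(\beta)|<\kappa$ for all $\beta\in[\alpha,\kappa)$;
\item[(A3)] all elements are steady.
\end{enumerate}
An \emph{extension} of $\B$ is an $\alpha$-algebra having $\B$ as a complete subalgebra, with the same action on $\B$.
\end{definition}

Clearly $\C_\kappa$ is a $0$-algebra, and an $\alpha$-algebra is a $\beta$-algebra for every $\beta\in[\alpha,\kappa)$. Each $\B(A)$ is mapped onto itself by all flips on $[\alpha,\kappa)$ and by $\Gamma_{A\setminus\alpha}$. We write $H_n\to H$ if every element of $H$ lies in almost all $H_n$; then $\dot y^{H_n}\to\dot y^H$ for every name $\dot y$ for a real.

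\begin{lemma} \label{lem:basic}
Let $\B$ be an $\alpha$-algebra and $H$ generic.
\begin{enumerate}
\item[(i)] If $\langle g_n:n\in\omega\rangle\in V$ and $g$ lie in $\Gamma_I$, with $I\subseteq[\alpha,\kappa)$ finite, and $g_nc\to gc$, then $g_nH\to gH$. In particular, $g'c=gc$ implies $g'H=gH$.
\item[(ii)] If $b$ is fixed by all flips on $\kappa\setminus A$, then $b\in\B(A)$.
\item[(iii)] If $A\subseteq A'$ and $b\in\B(A')$, then the projection of $b$ to $\B(A)$ is $\bigvee\{fb:f\text{ a flip on }A'\setminus A\}$.
\item[(iv)] Every $y\in2^\omega\cap V[H\cap\B(\alpha)]$ belongs to $N_{c_\alpha}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), apply (A3) to $gH$ and the $g_ng^{-1}$.

For (ii), let $g\in\Gamma_I$ with $I\cap A=\emptyset$. Let $g_n$ have the same first $n$ components as $g$, and the identity afterwards. Then $g_nH\to gH$. Also $g_nc=fc$ for some flip $f$ on $I$, so $g_nH=fH$, and thus $b\in g_nH$ iff $b\in H$. Hence $b\in gH$ iff $b\in H$. As $H$ is arbitrary, $gb=b$. Item (iii) follows from (ii).

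For (iv), let $\dot y$ be a $\B(\alpha)$-name, and suppose that some $b\in H$ forces $\dot y\res K_m\neq\dot c_\alpha\res K_m$ for all $m\geq m_0$. The flips contained in the sets $\{\alpha\}\times K_m$ can be listed in a sequence converging to the identity. So for large $m$ we have $b\in fH$ for all $f\subseteq\{\alpha\}\times K_m$. These flips fix $\dot y$, and one of them makes $c_\alpha$ agree with $y$ on $K_m$, a contradiction.
\end{proof}

\begin{remark} \label{rem:routine}
Every algebra that we build from an $\alpha$-algebra $\B$ will have a dense set of conditions of the following form: countably many elements of a single $\B(\alpha\cup J)$, with $J$ finite, on which the group acts, together with data from a fixed set of size $<\kappa$, on which it acts trivially.

Then (A1) is clear. By permuting coordinates, each $\Gamma^\beta$-orbit of conditions has a member with $J\subseteq\beta+\omega$. By (A2) for $\B$ there are thus fewer than $\kappa$ orbits. An element fixed by $\Gamma^\beta$ is the supremum of a union of orbits, so (A2) holds as well. It therefore suffices to check (A3), and only on a dense set. Note that elements of $\B$ remain steady, and that finite meets of steady elements are steady.

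For instance, if $|P|<\kappa$, then $\B\otimes P$ with the trivial action on $P$ is an extension of $\B$. In the same way, the direct limit of a chain of fewer than $\kappa$ many $\alpha$-algebras is an $\alpha$-algebra.
\end{remark}

\paragraph{Amalgamation modulo finite changes.}
A \emph{symmetry} of an $\alpha$-algebra is an automorphism $\theta$ that commutes with $\Gamma^\alpha$ and satisfies $\Vdash\theta(\dot c_\xi)\E\dot c_\xi$ for all $\xi$, with equality for $\xi\geq\alpha$. Symmetries can be extended by Shelah's amalgamation (\cite{Sh84}, \cite{JR93}).

\begin{lemma} \label{lem:extend}
Let $\B$ be an extension of the $\alpha$-algebra $\A$. Every symmetry $\theta$ of $\A$ extends to a symmetry of some extension of $\B$.
\end{lemma}
\begin{proof}
Let $\pi:\B\to\A$ be the projection; it commutes with $\Gamma^\alpha$. Force with the sequences $\langle b_j:j\in\mathbb Z\rangle$ of $\alpha$-finite elements of $\B$, almost all equal to $\mathbf 1$, such that $a=\bigwedge_j\theta^j\pi(b_j)\neq\0$. The order and the action are coordinatewise.

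Any nonzero $\alpha$-finite element below $b_j\wedge\theta^{-j}(a)$ can replace $b_j$. Hence the $j$th coordinate gives a complete embedding $e_j$ of $\B$, and $e_j=e_0\theta^j$ on $\A$. Identify $\B$ with $e_0[\B]$. All the $e_j$ agree on $\dot c_\xi$ for $\xi\geq\alpha$, so every $e_j(b)$ is steady, and conditions are finite meets of such elements. The shift sending $e_j(b)$ to $e_{j+1}(b)$ commutes with $\Gamma^\alpha$ and extends $\theta$.
\end{proof}

We also need to amalgamate along maps that are complete only on finitely many coordinates at a time. This is possible because we are free to change each $c_\xi$ in finitely many places.

\begin{definition}
Let $\delta\leq\gamma$, let $\Sa$ be a $\delta$-algebra and $\B$ a $\gamma$-algebra. An \emph{admissible map from $\Sa$ to $\B$} is a map $h$ from the $\delta$-finite elements of $\Sa$ into $\B$ such that
\begin{itemize}
\item $h$ is a complete homomorphism on $\Sa(\delta\cup J)$, for every finite $J$;
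\item $h$ commutes with $\Gamma^\gamma$;
\item $\Vdash h(\dot c_\xi)\E\dot c_\xi$ for all $\xi$, with equality for $\xi\geq\gamma$.
\end{itemize}
For $b\in\B$ and finite $J\subseteq[\delta,\kappa)$, let $\pi^h_J(b)$ be the least $a\in\Sa(\delta\cup J)$ with $b\leq h(a)$.
\end{definition}

An admissible map stays admissible when $\B$ is extended or $\gamma$ is increased. It is determined by its restrictions to the $\Sa(\delta\cup J)$ with $J\subseteq\gamma+\omega$, which take values in $\B(\gamma+\omega)$. So there are fewer than $\kappa$ admissible maps from $\Sa$ to $\B$.

For $a\in\Sa(\delta\cup J)$ we have $h(a)\wedge b\neq\0$ iff $a\wedge\pi^h_J(b)\neq\0$. For $J\subseteq J'$, the element $\pi^h_J(b)$ is the projection of $\pi^h_{J'}(b)$, so that
\begin{equation} \label{eq:proj}
\pi^h_J(b)=\bigvee\{f\pi^h_{J'}(b):f\text{ a flip on }J'\setminus J\}.
\end{equation}
Since $h$ commutes with $\Gamma^\gamma$, it follows that
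\begin{equation} \label{eq:tail}
\pi^h_{J'}(b)=\pi^h_J(b)\quad\text{if }b\in\B(\gamma\cup J)\text{ and }J'\setminus J\subseteq[\gamma,\kappa).
\end{equation}

\begin{lemma} \label{lem:amalgam}
Let $h_0,h_1$ be admissible maps from $\Sa$ to $\B$, and write $\pi^i_J=\pi^{h_i}_J$. There is an extension of $\B$ with a symmetry $\theta$ having the following property. Whenever $b_0,b_1\in\B(\gamma)$ and $\pi^0_\emptyset(b_0)\wedge\pi^1_\emptyset(b_1)\neq\0$, some nonzero $d\leq b_0\wedge\theta(b_1)$ satisfies
\[
d\wedge h_0(a)=d\wedge\theta h_1(a)\quad\text{for all }a\in\Sa(\delta).
\]
\end{lemma}
\begin{proof}
A condition is a tuple $(b_0,b_1,I,f)$, where $b_0,b_1\in\B$ are $\gamma$-finite, $I\subseteq[\delta,\gamma)$ is finite, $f$ is a flip on $I$, and
\[
a^*:=\pi^0_J(b_0)\wedge f\pi^1_J(b_1)\neq\0.
\]
Here $J$ is any finite set with $J\cap\gamma=I$ and $b_0,b_1\in\B(\gamma\cup J)$; by (\ref{eq:tail}) the choice is irrelevant. Put $(b_0',b_1',I',f')\leq(b_0,b_1,I,f)$ iff $b_i'\leq b_i$, $I'\supseteq I$ and $f'\res I=f$. If there are no conditions, there is nothing to prove. Otherwise let $\Am$ be the completion, with $\Gamma^\gamma$ acting on $b_0$ and $b_1$.

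Conditions can be extended in two ways. First, by (\ref{eq:tail}), any nonzero $\gamma$-finite element below $b_0\wedge h_0(a^*)$ can replace $b_0$, and likewise any one below $b_1\wedge h_1(fa^*)$ can replace $b_1$. Both meets are nonzero. Second, any $\xi\in[\delta,\gamma)\setminus I$ can be added to $I$. Indeed, for $J'=J\cup\{\xi\}$ we have $\pi^0_{J'}(b_0)\wedge f\pi^1_J(b_1)\neq\0$, and (\ref{eq:proj}) gives a flip $f'$ on $\{\xi\}$ with $\pi^0_{J'}(b_0)\wedge(f\cup f')\pi^1_{J'}(b_1)\neq\0$.

So an $\Am$-generic filter yields $\B$-generic filters $H_0,H_1$ and a set $F\subseteq[\delta,\gamma)\times\omega$ with finite sections. It consists of the conditions with $b_0\in H_0$, $b_1\in H_1$ and $F\res I=f$. For finite $J_0$ and $a\in\Sa(\delta\cup J_0)$ we have
\begin{equation} \label{eq:match}
h_0(a)\in H_0\iff h_1((F\res J_0)a)\in H_1.
\end{equation}
Otherwise, after possibly complementing $a$, some condition with $I\supseteq J_0\cap[\delta,\gamma)$ would satisfy $b_0\leq h_0(a)$ and $b_1\leq h_1(\neg fa)$, whence $a^*\leq a\wedge\neg a$.

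By (\ref{eq:match}) and admissibility, $\dot c_\xi^{H_0}\E\dot c_\xi^{H_1}$ for all $\xi$, with equality for $\xi\geq\gamma$. An element $g\in\Gamma^\gamma$ sends $(H_0,H_1,F)$ to $(gH_0,gH_1,F)$. Hence all conditions are steady, whichever of $H_0,H_1$ is used to read off $c$.

Let $e_i(b)=\bv{b\in\dot H_i}$. Embed $\B$ in the Boolean product $\B\times\Am\times\Am$ by $b\mapsto(b,e_0(b),e_1(b))$. This is an extension of $\B$, and $\theta(u,v,w)=(u,w,v)$ is a symmetry. For $b_0,b_1$ as in the statement, $p=(b_0,b_1,\emptyset,\emptyset)$ is a condition. Then $d=(\0,p,\0)$ works, by (\ref{eq:match}) with $J_0=\emptyset$.
\end{proof}

\paragraph{An amoeba for Cohen forcing.}
The next forcing is a variant of the universal meager forcing of \cite{Sh84}.

\begin{lemma} \label{lem:amoeba}
Every $\alpha$-algebra $\B$ has an extension adding a dense $G_\delta$ set $Z\subseteq2^\omega$ such that, in any further extension, each $x\in Z$ is Cohen over $V[H\cap\B(\alpha\cup J)]$ for every finite $J$.
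\end{lemma}
\begin{proof}
Let $H$ be $\B$-generic and $M_J=V[H\cap\B(\alpha\cup J)]$. Force over $V[H]$ with pairs $(s,D)$, where $s$ is a finite sequence of binary strings and $D=\langle D_k:k\in\omega\rangle\in\bigcup_JM_J$ is a sequence of dense open subsets of $2^{<\omega}$. Put $(s',D')\leq(s,D)$ iff $s\unlhd s'$, $D'_k\subseteq D_k$ for all $k$, and $s'(k)\in D_k$ for $|s|\leq k<|s'|$.

Let $\langle t_k:k\in\omega\rangle$ be the generic sequence. The generic filter consists of those $(s,D)$ such that $s$ is an initial segment of this sequence and $t_k\in D_k$ for all $k\geq|s|$. By density, for every $D$ as above, $t_k\in D_k$ for almost all $k$. Put
\[
Z=\{x\in2^\omega:(x\res k)\conc t_k\unlhd x\text{ for infinitely many }k\}.
\]
If $O\in M_J$ is dense open in $2^{<\omega}$, the sets $D_k=\{t:\forall\sigma\in2^k\ \sigma\conc t\in O\}$ show that each $x\in Z$ has an initial segment in $O$.

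In the two-step iteration use the conditions $(a,s,\dot D)$, with $a\in\B(\alpha\cup J)$ and $\dot D$ a nice $\B(\alpha\cup J)$-name for a sequence of dense open sets. Let the group act on $a$ and $\dot D$; it then fixes the $t_k$.

To check steadiness, suppose that $(s,D)$ is in the generic filter, $g_n\in\Gamma_I$ and $g_nc\to c$. Let $D^n=\dot D^{g_nH}$. Each string in $D_k$ lies in almost all $D^n_k$, and can be extended into the finitely many remaining ones. So $D^*_k=\bigcap_nD^n_k$ is dense open. As $D^*\in M_{I\cup J}$, almost all $t_k$ lie in $D^*_k$. For each of the finitely many other $k\geq|s|$ we have $t_k\in D_k$, so $t_k\in D^n_k$ for almost all $n$. Thus $(s,D^n)$ is in the generic filter for almost all $n$, as required.
\end{proof}

\paragraph{Perfect sets of generic filters.}
For the rest of this section fix ordinals $\delta+\omega\leq\gamma<\kappa$, a $\delta$-algebra $\Sa$, and a $\gamma$-algebra $\B$ extending $\Sa$. Fix also a $\B(\gamma)$-name $\dot x$ for an element of $2^\omega$ and a nonzero $b^*\in\B(\gamma)$ with
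\begin{equation} \label{eq:new}
b^*\Vdash\dot x\notin V[\dot H\cap\Sa(\delta+\omega)].
\end{equation}
For finite $I\subseteq[\delta,\gamma)$ let $\Sa_I=\Sa(\delta\cup I\cup[\gamma,\kappa))$, and let $\pi_I:\B\to\Sa_I$ be the projection. It commutes with $\Gamma^\gamma$. By lemma \ref{lem:basic}(ii) it therefore maps $\B(\gamma\cup J)$ into $\Sa(\delta\cup I\cup J)$, for $J\subseteq[\gamma,\kappa)$.

Given an $\Sa$-generic $G$, call a pair $(b,f)$ \emph{$I$-valid} if $b\leq b^*$ is $\gamma$-finite, $f$ is a flip on $I$, and $\pi_I(b)\in fG$. The next lemma says that $\dot x$ can be moved at the price of an arbitrarily small change in the $c_\xi$, $\xi\in I$. The walk by small steps in its proof is the idea behind Hjorth's turbulence (\cite{Hj00}; see \cite{LZ20} for its forcing form).

\begin{lemma} \label{lem:split}
Let $(b,f)$ be $I$-valid and $\varepsilon>0$. There are $k\in\omega$ and flips $f^0,f^1$ on $I$ such that, for $i=0,1$, the pair $(b\wedge\bv{\dot x(k)=i},f^i)$ is $I$-valid and $\nu(f^i\sd f)<\varepsilon$.
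\end{lemma}
\begin{proof}
Replacing $G$ by $fG$, assume $f=\emptyset$. Let $b\in\B(\gamma\cup J)$ with $J\subseteq[\gamma,\kappa)$ finite, and put
\begin{align*}
a_{k,i}&=\bigvee\{f'\pi_I(b\wedge\bv{\dot x(k)=i}):f'\text{ a flip on }I,\ \nu(f')<\varepsilon\},\\
a&=\pi_I(b)\wedge\bigwedge_k\neg(a_{k,0}\wedge a_{k,1}).
\end{align*}
These elements lie in $\Sa(\delta\cup I\cup J)$. Suppose the lemma fails; then $a\in G$, so $a\neq\0$. Let $\dot y$ be the name with $\bv{\dot y(k)=1}=a_{k,1}$. Two properties follow directly from the definitions:
\begin{enumerate}
\item[(a)] $a\wedge b\Vdash\dot x=\dot y$;
\item[(b)] if $G'$ is $\Sa$-generic, $f'$ is a flip on $I$ with $\nu(f')<\varepsilon$, and $a\in G'\cap f'G'$, then $\dot y^{G'}=\dot y^{f'G'}$.
\end{enumerate}
For (b), note that for each $k$ some $\pi_I(b\wedge\bv{\dot x(k)=i})$ lies in $G'$, and then $a_{k,i}$ lies in both filters.

Let $A,A'\subseteq[\delta,\kappa)$ be disjoint finite sets with a bijection $\xi\mapsto\xi'$ between them. For $U\subseteq\omega$ in $V$, let $\sigma^{A,A'}_U\in\Gamma^\delta$ exchange $c_\xi(k)$ and $c_{\xi'}(k)$ for all $\xi\in A$ and $k\in U$.

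\smallskip
\noindent\textsc{Claim.} \emph{Let $A$ be $I$ or $J$, let $A'$ be disjoint from $I\cup J$, and let $G'\ni a$ be $\Sa$-generic. For almost all $n$, the filter $\sigma^{A,A'}_{\omega\setminus n}G'$ contains $a$ and gives $\dot y$ the same value as $G'$.}
\smallskip

We drop the superscripts. Suppose first that $A=J$. Conjugating by a permutation of coordinates outside $I\cup J$, which fixes $a$ and $\dot y$, we may assume $A'\subseteq[\gamma,\kappa)$. The assertion then depends only on $G'\cap\Sa_I$, and this filter extends to a $\B$-generic $H'\ni b$. By steadiness in $\B$, we have $a\wedge b\in\sigma_{\omega\setminus n}H'$ for almost all $n$. Since $\Gamma^\gamma$ fixes $\dot x$, the assertion follows from (a).

Now suppose that $A=I$. Choose $N$ with $2^{-N}<\varepsilon$. For $j\leq2^N$ let
\[
U_{n,j}=\{k\geq n:(k\bmod2^N)<j\},\qquad G_{n,j}=\sigma_{U_{n,j}}G'.
\]
By steadiness in $\Sa$, for almost all $n$ every $G_{n,j}$ contains $a$. Fix such an $n\geq2^N$ and $j<2^N$, and let $W=U_{n,j+1}\setminus U_{n,j}$, so that $\nu(W)<\varepsilon$. By lemma \ref{lem:basic}(i),
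\[
\sigma_{W\cap l}\,G_{n,j}\to G_{n,j+1}\qquad(l\to\infty).
\]
By the same lemma, the filter on the left equals $f''f'G_{n,j}$ for some flips $f'\subseteq I\times W$ and $f''\subseteq A'\times W$. For large $l$ it contains $a$. As $f''$ fixes $a$ and $\dot y$, it then gives $\dot y$ the same value as $G_{n,j}$, by (b). Passing to the limit, so does $G_{n,j+1}$. Since $G_{n,0}=G'$ and $G_{n,2^N}=\sigma_{\omega\setminus n}G'$, the claim is proved.

\smallskip
Since $\0\neq a\leq\pi_I(b)$, there is a $\B$-generic $H\ni a\wedge b$. Let $G'=H\cap\Sa$, and choose disjoint $I',J'\subseteq[\delta,\delta+\omega)\setminus I$ of the same sizes as $I,J$. By (a) and two applications of the claim, $\dot x^H=\dot y^{gG'}$ for some $g=\sigma^{I,I'}_{\omega\setminus m}\sigma^{J,J'}_{\omega\setminus n}$.

Let $\rho=\sigma^{I,I'}_\omega\sigma^{J,J'}_\omega$. The sequences $gc$ and $\rho c$ differ by a flip $f'$, so $gG'=f'\rho G'$. Hence $\dot x^H=(\rho f'\dot y)^{G'}$. But $\rho f'\dot y$ is an $\Sa(\delta\cup I'\cup J')$-name, which contradicts (\ref{eq:new}).
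\end{proof}

\begin{lemma} \label{lem:perfect}
There is an extension $\B'$ of $\B$ such that every $\B'$-generic $H\ni b^*$ determines, for each $t\in2^\omega$ in any further extension, a $\B$-generic filter $H_t\ni b^*$, with the following properties:
\begin{enumerate}
\item[(i)] $t\mapsto\dot x^{H_t}$ is continuous and injective;
\item[(ii)] $H_t\cap\Sa_\emptyset=H\cap\Sa_\emptyset$;
\item[(iii)] $\dot c_\xi^{H_t}\E c_\xi$ for all $\xi$, with equality for $\xi\notin[\delta,\gamma)$;
\item[(iv)] $(gH)_t=g(H_t)$ for all $g\in\Gamma^\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Work in a $\B$-generic extension below $b^*$, and let $G$ be the induced filter on $\Sa$. The forcing $\T$ consists of the tuples
\[
p=(n,I,\varepsilon,\langle b_s,f^s:s\in2^n\rangle),
\]
where $I\subseteq[\delta,\gamma)$ is finite, $\varepsilon>0$ is rational, and each $(b_s,f^s)$ is $I$-valid. Put $p'\leq p$ iff $n'\geq n$, $I'\supseteq I$, and for all $s'\in2^{n'}$ and $s=s'\res n$,
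\[
b'_{s'}\leq b_s\quad\text{and}\quad\nu\bigl((f'^{s'}\res I)\sd f^s\bigr)\leq\varepsilon-\varepsilon'.
\]
Below $\neg b^*$ let $\T$ be trivial. Let $\B'$ be the completion of $\B*\dot\T$. A tuple $p$ belongs to $\dot\T$ with Boolean value $b^*\wedge\bigwedge_sf^s\pi_I(b_s)$. So $\Gamma^\gamma$ acts on $\B'$, by acting on $\B$ and on the $b_s$.

\emph{Steadiness.} Suppose $g_k\in\Gamma_{I_0}$, with $I_0\subseteq[\gamma,\kappa)$ finite, $g_kc\to c$, and $p\in\T$. By steadiness in $\B$, almost all $g_k^{-1}p$ are in $\T$. We must show that $p$ forces almost all of them into the generic filter.

Let $q\leq p$ have index set $I$ and pairs $(b_s,f^s)$. For each $s$, extend $f^sG\cap\Sa_I$ to a $\B$-generic filter containing $b_s$. That filter has the same $c_\xi$ for $\xi\geq\gamma$, so it contains
\[
b'_s=b_s\wedge\bigwedge_{k\geq m}g_k^{-1}b_s
\]
for some $m$. Thus $(b'_s,f^s)$ is $I$-valid. Replacing each $b_s$ by $b'_s$, we get an extension of $q$ below almost all $g_k^{-1}p$. So $\B'$ is an extension of $\B$.

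\emph{Dense sets.} One can increase $n$ by repeating pairs, and decrease $\varepsilon$. One can enlarge $I$ to $I'$, because $\pi_I(b_s)$ is the supremum of the $f\pi_{I'}(b_s)$, for $f$ a flip on $I'\setminus I$. One can move every $b_s$ into a given dense open subset of $\B$ from $V$, because $\pi_I$ preserves suprema and $f^sG$ is generic.

Finally, for distinct $s,s'\in2^n$ one can make $b_s$ and $b_{s'}$ disagree on a bit of $\dot x$. To do so, apply lemma \ref{lem:split} to $(b_s,f^s)$ and $\varepsilon/2$, obtaining $k$. Strengthen $b_{s'}$ to decide $\dot x(k)$, take at $s$ the pair giving the opposite value, and halve $\varepsilon$.

\emph{The filters $H_t$.} Let $T$ be the generic filter on $\T$, and let $H_t$ be generated by the elements $b_{t\res n}$ of the conditions in $T$. By the density facts above, $H_t$ is generic and (i) holds. Item (iv) is clear.

Let $p\in T$ and $s=t\res n$. If $a\in\Sa_I$ and $b_s\leq a$, then $\pi_I(b_s)\leq a$, so $a\in f^sG$. Since $f^s$ fixes $\Sa_\emptyset$ pointwise, this gives (ii), and with it the equalities in (iii). It also shows that if $\xi\in I$ and $b_s$ decides $\dot c_\xi\res K_m$, then $\dot c^{H_t}_\xi\sd c_\xi$ agrees with $f^s_\xi$ on $K_m$. Applying this to extensions of $p$ in $T$, one for each $m$, we get
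\[
\nu\bigl(\dot c^{H_t}_\xi\sd c_\xi\sd f^s_\xi\bigr)\leq\varepsilon\qquad(\xi\in I).
\]
As $f^s_\xi$ is finite and $\varepsilon$ can be taken arbitrarily small, (iii) follows.
\end{proof}

\section{Baire and perfect sets without Lebesgue} \label{sec:model}

We now prove theorem \ref{thm:model}. The lower bound is classical: under DC and $\psp$, the cardinal $\omega_1$ is inaccessible in $L[x]$ for every real $x$.

For the upper bound we build a chain $\langle\D_\alpha:\alpha<\kappa\rangle$ in which $\D_\alpha$ is an $\alpha$-algebra. Let $\D_0=\C_\kappa$, and take direct limits at limit stages. The algebra $\D_{\alpha+1}$ is an extension of $\D_\alpha$, regarded from then on as an $(\alpha+1)$-algebra. Write $\A_\alpha=\D_\alpha(\alpha)$, and let $\C=2^{<\omega}$ be Cohen forcing. The successor steps carry out the following tasks.
\begin{enumerate}
\item For cofinally many $\alpha$, we let $\D_{\alpha+1}=\D_\alpha\otimes\mathrm{Coll}(\omega,\alpha)$.
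\item For cofinally many $\alpha$, we apply lemma \ref{lem:amoeba} to $\D_\alpha$, adding a set $Z_\alpha$.
\item Suppose that $\delta+\omega\leq\gamma$, that $\dot x$ is a nice $\A_\gamma$-name for a real, and that a nonzero $b^*\in\A_\gamma$ forces $\dot x\notin V[\dot H\cap\A_{\delta+\omega}]$. At some $\alpha\geq\gamma$ we apply lemma \ref{lem:perfect} to $\dot x$ and $b^*$, with $\Sa=\D_\delta$ and $\B=\D_\alpha$.
\item Suppose that $\delta\leq\gamma$, that $\Sa$ is $\D_\delta$ or $\D_\delta\otimes\C$, and that $h_0,h_1$ are admissible maps from $\Sa$ to $\D_\gamma$. At cofinally many $\alpha\geq\gamma$ we apply lemma \ref{lem:amalgam} to them, with $\B=\D_\alpha$.
\item Each symmetry created in task 4 is extended at cofinally many later stages $\alpha$. At such a stage the union of its earlier versions determines a symmetry of some $\D_\beta$, $\beta\leq\alpha$, and we apply lemma \ref{lem:extend} with $\A=\D_\beta$ and $\B=\D_\alpha$.
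\end{enumerate}
Each stage creates fewer than $\kappa$ new tasks, so the usual book-keeping applies. Let $\D=\A_\kappa$ be the direct limit of the chain.

\begin{lemma} \label{lem:cc}
The algebra $\D$ is $\kappa$-cc, and $\D=\bigcup_{\alpha<\kappa}\A_\alpha$. If $H$ is $\D$-generic, then in $V[H]$ we have $\kappa=\omega_1$, every real lies in some $V[H\cap\A_\alpha]$ with $\alpha<\kappa$, and each of these models has countably many reals.
\end{lemma}
\begin{proof}
The $\A_\alpha$, $\alpha<\kappa$, form an increasing chain of complete subalgebras of size $<\kappa$. Let $\lambda\leq\kappa$ be a limit and $b\in\A_\lambda$ nonzero. Pick a nonzero $p\leq b$ in some $\D_\alpha(\alpha\cup J)$, with $\alpha<\lambda$ and $J$ finite. The supremum of the $fp$, for $f$ a flip on $J\setminus\lambda$, is below $b$. It lies in $\D_\alpha(\alpha\cup(J\cap\lambda))$, hence in some $\A_\beta$ with $\beta<\lambda$.

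Thus $\A_\lambda$ is the direct limit of its predecessors. The standard pressing-down argument shows that $\D$ is $\kappa$-cc. The rest follows from task 1 and the inaccessibility of $\kappa$.
\end{proof}

Fix a $\D$-generic $H$, and let
\[
X=\{(\xi,y)\in\kappa\times2^\omega:y\E c_\xi\},
\]
with canonical name $\dot X$. By task 5, each symmetry created in task 4 extends to an automorphism $\theta$ of $\D$, and $\Vdash\theta(\dot X)=\dot X$. Formulas below may contain ordinal parameters.

\begin{lemma} \label{lem:homog}
Let $\Sa,h_0,h_1$ be as in task 4, and let $\dot y$ be an $\Sa(\delta)$-name for a tuple of reals. If $b_0\Vdash_{\D}\Phi(h_0(\dot y),\dot X)$ and $b_1\Vdash_{\D}\neg\Phi(h_1(\dot y),\dot X)$, then
\[
\pi^{h_0}_\emptyset(b_0)\wedge\pi^{h_1}_\emptyset(b_1)=\0.
\]
\end{lemma}
\begin{proof}
Suppose not. Take a stage $\alpha$ that treats $h_0,h_1$ and has $b_0,b_1\in\A_\alpha$. Let $\theta$ and $d$ be given by lemma \ref{lem:amalgam}, and extend $\theta$ to $\D$. Then $d$ forces $h_0(\dot y)=\theta h_1(\dot y)$. It forces $\Phi$ of this tuple because $d\leq b_0$, and $\neg\Phi$ because $d\leq\theta(b_1)$.
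\end{proof}

\begin{lemma} \label{lem:bp}
In $V[H]$, every set $A=\{x\in2^\omega:\Phi(x,r,X)\}$, with $r$ a real, has the Baire property.
\end{lemma}
\begin{proof}
Choose a stage $\delta$ of task 2 such that $r$ has an $\A_\delta$-name $\dot r$, and let $\Sa=\D_\delta\otimes\C$. Since the action on $\C$ is trivial, $\Sa(\delta\cup J)=\D_\delta(\delta\cup J)\otimes\C$.

Let $\dot x$ be a nice name forced to lie in $\dot Z_\delta$. It is an $\A_\gamma$-name for some $\gamma>\delta$. By lemma \ref{lem:amoeba}, it is forced that $\dot H\cap\D_\delta(\delta\cup J)$ and $\dot x$ generate a generic filter on $\Sa(\delta\cup J)$. Let $h_{\dot x}(a)$ be the Boolean value of $a$ belonging to this filter. As $\Gamma^\gamma$ fixes $\dot x$, the map $h_{\dot x}$ is admissible from $\Sa$ to $\D_\gamma$. It fixes $\dot r$ and sends the name for the $\C$-generic real to $\dot x$.

Taking suprema over all such $\dot x$, put
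\[
a^+=\bigvee_{\dot x}\pi^{h_{\dot x}}_\emptyset\bigl(\bv{\Phi(\dot x,\dot r,\dot X)}\bigr),\qquad
a^-=\bigvee_{\dot x}\pi^{h_{\dot x}}_\emptyset\bigl(\bv{\neg\Phi(\dot x,\dot r,\dot X)}\bigr).
\]
By lemma \ref{lem:homog}, these are disjoint elements of $\A_\delta\otimes\C$. Every $x\in Z_\delta$ has a name as above. So the filter generated by $H\cap\A_\delta$ and $x$ contains $a^+$ if $x\in A$, and contains $a^-$ otherwise. Containing $a^+$ is an open condition on $x$. Hence $A$ agrees with an open set on the comeager set $Z_\delta$.
\end{proof}

\begin{lemma} \label{lem:psp}
In $V[H]$, every uncountable set $A=\{x\in2^\omega:\Phi(x,r,X)\}$, with $r$ a real, has a perfect subset.
\end{lemma}
\begin{proof}
Let $\dot r$ be an $\A_\delta$-name for $r$. By lemma \ref{lem:cc}, there are a nice name $\dot x$ and $b^*\in H$ forcing both $\Phi(\dot x,\dot r,\dot X)$ and $\dot x\notin V[\dot H\cap\A_{\delta+\omega}]$. Let $\alpha$ be the stage at which task 3 treats them, and let $H_t$ be the resulting $\D_\alpha$-generic filters. By lemma \ref{lem:perfect}(i) it suffices to show that $\dot x^{H_t}\in A$ for all $t\in2^\omega\cap V[H]$.

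Let $\dot t$ be an $\A_\beta$-name for a real, with $\beta>\alpha$. Agree that $H_t=H\cap\D_\alpha$ when $b^*\notin H$, and put $h(b)=\bv{b\in\dot H_{\dot t}}$ for $b\in\D_\alpha$. Since $\dot H_{\dot t}$ is forced to be generic, $h$ is a complete homomorphism into $\D_\beta$. By items (iii) and (iv) of lemma \ref{lem:perfect} it is admissible from $\D_\alpha$ to $\D_\beta$, and by item (ii) it fixes $\dot r$. The inclusion map is admissible too.

Suppose that a nonzero $b_1\leq b^*$ forces $\neg\Phi(h(\dot x),\dot r,\dot X)$. Lemma \ref{lem:homog}, applied to the inclusion, $h$ and $\dot y=(\dot x,\dot r)$, gives $b^*\wedge\pi^h_\emptyset(b_1)=\0$. But $b_1\leq b^*\leq h(b^*)$, so $\0\neq\pi^h_\emptyset(b_1)\leq b^*$, a contradiction.
\end{proof}

Now consider the inner model $L(2^\omega,X)$ of $V[H]$. As usual it satisfies ZF+DC, and each of its elements is definable in $V[H]$ from $X$, a real and ordinals. Witnesses for the Baire property and for the perfect set property are coded by reals, so lemmas \ref{lem:bp} and \ref{lem:psp} transfer to it.

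The sequence $\langle N_{c_\xi}:\xi<\kappa\rangle$ can be computed from $X$, and it covers $2^\omega$ by lemmas \ref{lem:cc} and \ref{lem:basic}(iv). By fact \ref{fact:fubini},
\[
L(2^\omega,X)^{V[H]}\models\bp\wedge\psp\wedge\neg\lm,
\]
which proves theorem \ref{thm:model}.

\section{Lebesgue from Baire and splitting} \label{sec:positive}

In this section we work in ZF+DC. Universally Baire sets are measurable \cite{FMW92}, essentially because they have the Baire property in a non-separable space built from all closed sets of positive measure. From $\bp$ we get this information only for countably many closed sets at a time, and each instance may decide the given set on a null set only. We use $\spl$ to collect an analytic family of instances whose union is large.

Let $\Omega$ be countably infinite. We say that $z\subseteq\Omega$ \emph{hits} $W$ if $z\cap W$ is infinite. A family of subsets of $\Omega$ is \emph{countably hitting} if any countably many infinite subsets of $\Omega$ are hit by a single member.

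\begin{lemma} \label{lem:witness}
Assume $\spl$. Let $Y$ be a Polish space, and let $Q\subseteq\mathcal P(\Omega)\times Y$ have countably hitting domain. Then so does some analytic $Q'\subseteq Q$.
\end{lemma}
\begin{proof}
Assume $\Omega=\omega$. Fix an ordering $\prec$ of $\omega$ isomorphic to the rationals, and a Borel surjection $\psi:2^\omega\to\mathcal P(\omega)\times Y$. For infinite $u=\{k_0<k_1<\dots\}$ define $\hat u\in2^\omega$ by $\hat u(i)=1$ iff $k_{2i}\prec k_{2i+1}$. Let $\mathcal Z$ consist of those $u$ such that $\psi(\hat u)$ is a pair $(z,y)\in Q$ with $u\subseteq z$.

We check that $\mathcal Z$ is countably splitting. Let $W_i$, $i\in\omega$, be infinite sets, each listed infinitely often. Choose $\psi(v)=(z,y)\in Q$ such that $z$ hits all $W_i$ and all sets $\{k:k\prec m\}$ and $\{k:m\prec k\}$. Recursively pick $k_{2i}\in z\cap W_i$, skipping at least one new element of $W_i$. Then pick a larger $k_{2i+1}\in z$ on the $\prec$-side of $k_{2i}$ prescribed by $v(i)$. The resulting $u$ lies in $\mathcal Z$ and splits every $W_i$.

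If $\mathcal Z'\subseteq\mathcal Z$ is analytic and countably splitting, take $Q'=\{\psi(\hat u):u\in\mathcal Z'\}$.
\end{proof}

\begin{remark} \label{rem:psp}
It follows that $\spl\Rightarrow\psp$. Given an uncountable $A\subseteq2^\omega$, let $\Omega=2^{<\omega}$ and $B_y=\{y\res n:n\in\omega\}$. An infinite set is almost contained in at most one $B_y$, so $Q=\{(\Omega\setminus B_y,y):y\in A\}$ has countably hitting domain. The range of $Q'$ is an analytic subset of $A$. It is uncountable, since no member of the domain of $Q'$ hits all the corresponding $B_y$. So it has a perfect subset.
\end{remark}

\begin{lemma} \label{lem:main}
Assume $\spl$. Let $R\subseteq2^\omega\times2^\omega$ satisfy
\begin{itemize}
\item[$(*)$] for every continuous $\psi:\omega^\omega\to2^\omega$ there are a dense $G_\delta$ set $C\subseteq\omega^\omega$ and a continuous $\chi:C\to2^\omega$ with $(\psi(x),\chi(x))\in R$ for all $x\in C$.
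\end{itemize}
Then $R$ has an analytic subset with co-null domain.
\end{lemma}
\begin{proof}
Fix $\eta\in(0,1)$. It is enough to find an analytic $R'\subseteq R$ whose domain meets every closed set of measure $>\eta$, since that domain then has measure $\geq1-\eta$. Write $\mu_\sigma(F)=\mu(F\cap[\sigma])/\mu([\sigma])$.

A \emph{scheme} is a family $S=\langle\sigma_s,\tau_s:s\in\omega^{<\omega}\rangle$ of binary strings, with $\sigma_\emptyset=\emptyset$, such that $\sigma_s$ and $\tau_s$ have length $\geq|s|$, both are $\unlhd$-increasing in $s$, and
\[
S(x):=\Bigl(\bigcup_n\sigma_{x\res n},\bigcup_n\tau_{x\res n}\Bigr)\in R\quad\text{for all }x\in\omega^\omega.
\]
A \emph{$\sigma$-test} is a set $w$ of extensions of $\sigma$, all of the same length, such that $[w]=\bigcup_{\rho\in w}[\rho]$ satisfies $\mu_\sigma([w])\geq\eta$. Let $\Omega$ be the set of triples $(s,\sigma,w)$, where $s\in\omega^{<\omega}$ and $w$ is a $\sigma$-test. Fixing $s$ and $\sigma$ gives a \emph{column} of $\Omega$.

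A scheme \emph{passes} $(s,\sigma,w)$ if $\sigma\neq\sigma_s$, or $\sigma_{s\conc j}\in w$ for some $j$. Let $Q$ be the set of pairs $(z,S)$ such that $z\subseteq\Omega$ and $S$ is a scheme which, in each column, passes all but finitely many elements of $z$.

\smallskip
\noindent\textsc{Step 1}: \emph{the domain of $Q$ is countably hitting.}

Let $W_n\subseteq\Omega$ be infinite, for $n\in\omega$. Shrinking them, we may assume that each $W_n$ either lies in one column or has at most one point in each column. In the first case put
\[
L_n=\{y:y\in[w]\text{ for infinitely many }(s,\sigma,w)\in W_n\},
\]
so that $\mu_\sigma(L_n)\geq\eta$. Choose a countable family $\mathcal F$ of non-null closed sets that contains $2^\omega$, is closed under non-null intersections with basic open sets, and contains a subset of $F\cap L_n$ whenever $F\in\mathcal F$ and $F\cap L_n$ is not null.

Let $\mathcal T$ be the tree of finite sequences of pairs $(\sigma,F)$ with
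\[
F\in\mathcal F,\qquad F\subseteq[\sigma],\qquad\mu_\sigma(F)>1-\eta,
\]
which start with $(\emptyset,2^\omega)$, and along which the strings strictly increase and the sets decrease. By the Lebesgue density theorem each node has infinitely many immediate successors, so $[\mathcal T]$ is a copy of $\omega^\omega$. Let $\psi$ send a branch to the union of its strings. Take $\chi$ and $C=\bigcap_kO_k$ from $(*)$, with the $O_k$ dense open.

Call a node $t$ \emph{$k$-good} if $[t]\subseteq O_k$ and the first $k+1$ bits of $\chi$ are constant on $[t]\cap C$. The $k$-good nodes are dense and closed under extension. Let $t_\emptyset$ be the root, and let $\langle t_{s\conc j}:j\in\omega\rangle$ list all $|s|$-good proper extensions of $t_s$. Let $(\sigma_s,F_s)$ be the last entry of $t_s$, and let $\tau_s$ consist of the first $|s|$ bits of $\chi$ on $[t_s]\cap C$. For every $x$ the branch $\bigcup_nt_{x\res n}$ lies in $C$, so we have defined a scheme $S$.

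We claim that $S$ passes infinitely many elements of each $W_n$ lying in a column $(s,\sigma)$. We may assume $\sigma=\sigma_s$. Since $\mu_\sigma(F_s)>1-\eta$, the set $F_s\cap L_n$ is not null. So $t_s$ has an $|s|$-good extension $t'$ whose last set $F'$ is contained in $L_n$. Let $y\in F'$ be a density point of $F'$.

For every sufficiently long $\rho\unlhd y$, the sequence $t'\conc(\rho,F'\cap[\rho])$ is a node, so $\rho=\sigma_{s\conc j}$ for some $j$. As $y\in L_n$, and there are only finitely many tests of each length, infinitely many tests from $W_n$ contain such a $\rho$. This proves the claim.

Finally, choose a set with at most one point in each column that hits all $W_n$ of the second kind. Let $z$ be its union with the set of triples passed by $S$. Then $(z,S)\in Q$, and $z$ hits every $W_n$.

\smallskip
\noindent\textsc{Step 2}: \emph{the analytic subrelation.}

Take $Q'\subseteq Q$ from lemma \ref{lem:witness}, and let
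\[
R'=\{S(x):x\in\omega^\omega\text{ and }(z,S)\in Q'\text{ for some }z\}.
\]
This is an analytic subset of $R$. Let $P$ be closed with $\mu(P)>\eta$, and call $\sigma$ \emph{heavy} if $\mu_\sigma(P)>\eta$. For heavy $\sigma$, let $w^\sigma_n$ be the set of its heavy extensions of length $n$. By the density theorem, $w^\sigma_n$ is a $\sigma$-test for almost all $n$.

Choose $(z,S)\in Q'$ such that $z$ hits $\{(s,\sigma,w^\sigma_n):n\in\omega\}\cap\Omega$ for every $s$ and every heavy $\sigma$. If $\sigma_s$ is heavy, then $S$ passes some $(s,\sigma_s,w^{\sigma_s}_n)$, so some $\sigma_{s\conc j}$ is heavy. As $\sigma_\emptyset$ is heavy, there is $x$ such that all $\sigma_{x\res n}$ are heavy. Since $P$ is closed, the first coordinate of $S(x)$ lies in $P$.
\end{proof}

\begin{lemma} \label{lem:laver}
Comeager uniformization and $\ell$-regularity together imply $\spl$.
\end{lemma}
\begin{proof}
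Let $\mathcal Z$ be countably splitting. Say that $z$ \emph{fits} $h\in\omega^\omega$ if, for almost all $n$, we have $h(n)\in z$ iff $n$ is even. Let $A$ be the set of $h$ that are fitted by some $z\in\mathcal Z$. Then $A$ meets the body of every Laver tree: take $z\in\mathcal Z$ splitting all the infinite successor sets, and choose successors alternately in and out of $z$.

By $\ell$-regularity, the complement of $A$ is not strongly dominating. So for some $d$ the set
\[
B=\{h\in\omega^\omega:\forall n\ h(n)\geq d(h\res n)\}
\]
is contained in $A$. As $B$ is a copy of $\omega^\omega$, there is a Borel map $h\mapsto z_h\in\mathcal Z$, defined on a comeager Borel subset of $B$, such that $z_h$ fits $h$.

For every infinite $W\subseteq\omega$, comeager many $h\in B$ take infinitely many values in $W$ both at even and at odd places, and then $z_h$ splits $W$. Hence the range of the map is an analytic countably splitting subfamily of $\mathcal Z$.
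\end{proof}

\begin{proof}[Proof of theorem \ref{thm:positive}]
(i) Let $R$ be the graph of the characteristic function of $A\subseteq2^\omega$. By $\bp$ it satisfies $(*)$. By lemma \ref{lem:main}, the set $A$ and its complement contain analytic sets whose union is co-null. So $A$ is measurable.

(ii) Apply the covering property to the closed nowhere dense sets. Given $A$, let $U$ be the union of the basic open sets in which $A$ is comeager. Then $A\setminus U$ has no non-meager analytic subset, so it is meager; this gives $\bp$. Next apply it to the closed sets $\{z:z\cap W=\emptyset\}$ and $\{z:W\subseteq z\}$, for infinite $W$. A family is covered by countably many of these iff it is not countably splitting; this gives $\spl$. Now use (i).

The dihypergraph dichotomy yields these two instances of the covering property. (An equivalence between the two principles is announced in \cite{SS23}; we include the part we need.) The dichotomy concerns a box-open set $\mathcal H\subseteq A^\omega$ of non-constant sequences. It says that either $A$ is a countable union of sets containing no sequence from $\mathcal H$, or there is a continuous $\varphi:\omega^\omega\to A$ sending every sequence of the form $\langle t\conc n\conc x_n:n\in\omega\rangle$ into $\mathcal H$.

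In both instances the family $\mathcal F$ covers each point. Let $\mathcal H$ consist of the sequences in $A$ whose set of cluster points is contained in no member of $\mathcal F$. This set is box-open, since moving the $n$th term by less than $2^{-n}$ does not change the cluster points. A set containing no sequence from $\mathcal H$ lies in a member of $\mathcal F$, as one sees by listing a dense subset with infinite repetitions. In the second alternative, the Baire category theorem shows that the range of $\varphi$ is not covered by countably many members of $\mathcal F$.

(iii) First, Ramsey uniformization implies $\ell$-regularity. Let $A$ be strongly dominating, and enumerate $\omega^{<\omega}$ as $\langle t_k:k\in\omega\rangle$. For infinite $v\subseteq\omega$, let $d_v(t_k)$ be the $k$th element of $v$. On some $[u]^\omega$ there is a Borel map $v\mapsto h_v\in A$ with $h_v(n)\geq d_v(h_v\res n)$ for almost all $n$. Its range is analytic and strongly dominating, and every such set contains the body of a Laver tree (\cite{GRSS95}; see also \cite{Mi12}).

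So in either case $\spl$ holds by lemma \ref{lem:laver}, and $\psp$ holds by remark \ref{rem:psp}. By comeager uniformization, every $R$ with full domain satisfies $(*)$. Lemma \ref{lem:main} and the Jankov--von Neumann theorem give a measurable uniformization of $R$ on a co-null set, and hence a Borel one on a smaller co-null set. Applying this to characteristic functions, we get $\lm$.
\end{proof}

\begin{remark}
All auxiliary sets in this section are projective in the given ones. So the same proofs give, in ZFC, the versions of theorem \ref{thm:positive} in which hypotheses and conclusions are restricted to projective sets.
\end{remark}

\section{Concluding remarks and open questions}

Under $\bp$, the perfect set property does not yield measurability, while the splitting dichotomy does. Several natural hypotheses are not settled by either theorem.
\begin{itemize}
\item[(Q1)] Does $\bp$, together with the Ramsey property of all sets, imply $\lm$? By theorem \ref{thm:positive}(iii), a counterexample must violate comeager or Ramsey uniformization.
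\item[(Q2)] Do comeager uniformization and $\psp$ imply $\lm$? We do not know whether comeager uniformization holds in the model of section \ref{sec:model}.
\item[(Q3)] Can $\spl$ be replaced in theorem \ref{thm:positive}(i) by the two-dimensional open graph dichotomy, or by the Hurewicz dichotomy?
\item[(Q4)] Is there a projective version of theorem \ref{thm:model}, in the spirit of \cite{FS20}? The natural attempt is to code the set $X$ by reals without selecting representatives of its classes.
\end{itemize}

\end{document}
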